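# Non-uniqueness for the two-dimensional Navier–Stokes equations in $C([0,T];L^2)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every divergence-free $u_0\in L^2$, on $\mathbb R^2$ or $\mathbb T^2$, is the initial value of infinitely many mild solutions of the unforced Navier–Stokes equations in $C([0,T];L^2)$. This settles the two-dimensional case of the unconditional uniqueness problem in $C_tL^d$, with the opposite answer to that in dimensions $d\ge3$. Any continuous nonnegative energy profile occurs. Uniqueness fails in $C_tL^{2,q}$ and $C_t\dot B^0_{2,q}$ for every $q>1$, which is sharp. The same proof gives non-uniqueness in $C_tL^2$ at the Lions exponent in every dimension.

## 1. Introduction

Let $d\ge 2$, let $\Omega=\mathbb R^d$ or $\mathbb T^d=\mathbb R^d/\mathbb Z^d$, and let $\mathbb P$ be the Leray projection. Put
$$\gamma=1+\tfrac d2,\qquad L=(-\Delta)^{\gamma/2}.$$
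We study
$$\partial_tu+Lu+\mathbb P\operatorname{div}(u\otimes u)=0,\qquad \operatorname{div}u=0. \tag{NS}$$
For $d=2$ this is the usual Navier–Stokes system. For $d\geq3$ it is the hyperdissipative system with $(-\Delta)^\alpha$ at the Lions exponent $\alpha=(d+2)/4$.

A *solution* is a divergence-free $u\in C([0,T];L^2)$ satisfying (NS) in distributions. Since $u\otimes u\in C_tL^1$, all terms of (NS) lie in $C_tH^{-d-1}$. Hence (NS) is equivalent to the mild formulation
$$u(t)=e^{-tL}u(0)-\int_0^te^{-(t-s)L}\,\mathbb P\operatorname{div}(u\otimes u)(s)\,ds .$$
Each divergence-free $u_0\in L^2$ has exactly one solution that also lies in $L^2_tH^{\gamma/2}$, and this solution satisfies the energy equality [15]. We call it the *Leray solution*. The unconditional uniqueness problem asks whether it is the only solution.

### Previous results

For the usual Navier–Stokes equations with $d\ge3$, Furioli, Lemarié-Rieusset and Terraneo [13] proved uniqueness in $C_tL^d$; see also [16]. The proofs fail for $d=2$. That case is stated as open by Lemarié-Rieusset [14] on $\mathbb T^2$ and, in 2026, by Cheskidov and Hou [6] on $\mathbb R^2$. The closest results are the following.

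* **Uniqueness in smaller spaces.** Uniqueness holds in $C_tL^{2,1}(\mathbb T^2)$ [14, Proposition 1] and in $C_t\dot B^0_{2,1}(\mathbb R^2)$ [10, Proposition 4.5]. Radu [19] obtains it in $C_tL^{2,q}(\mathbb T^2)$, $1<q<2$, under an additional $L^\infty$ smoothing hypothesis.
* **Non-uniqueness in larger spaces.** On $\mathbb T^2$, uniqueness fails in $C_tL^p$ for $p<2$ (Cheskidov and Luo [7]) and in Besov spaces of negative regularity [6].
* **The forced stationary problem.** For each $q>1$, Fujii [12] finds a force in $\dot B^{-2}_{2,q}(\mathbb R^2)$ with two small stationary solutions in $\dot B^0_{2,q}$. His classification for the unforced Cauchy problem [11] assumes $d\ge3$.
* **Weaker dissipation.** Non-uniqueness in $C_tL^2$ is known strictly below the Lions exponent. For $d=3$, Buckmaster and Vicol [4] treated $\alpha=1$, and [3, 18] reached all $\alpha<5/4$. For $d=2$ and $\alpha<1$ see [17]. Above the Lions exponent, uniqueness in $C_tL^2$ holds (see [6, §2]).

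Uniqueness in $C_tL^2(\mathbb T^2)$ has sometimes been quoted as a consequence of [13], for example as background in [7, Theorem 1.1]. Theorem A shows that this statement is false.

### New results

**Theorem A.** *Let $d=2$ and $T>0$.*

1. *Every divergence-free $u_0\in L^2(\Omega)$ is the initial value of infinitely many solutions. They can be taken arbitrarily close to the Leray solution in $C_tL^2$ and different from it at every $t>0$. If $u_0$ is not constant, it also has infinitely many solutions with constant energy.*
2. *For every continuous $E:[0,T]\to[0,\infty)$ there is a solution with $\|u(t)\|_2^2=E(t)$ for all $t$.*
3. *There are nonzero solutions with $u(0)=0$ that lie in $C_tL^{2,q}$ and in $C_t\dot B^{2/p-1}_{p,q}$ for all $q>1$ and $1\le p\le\infty$.*
4. *Every weak solution of the Euler equations in $C([0,T];L^2(\mathbb T^2))$ is a strong $C_tL^2$ limit of solutions of the Navier–Stokes equations with viscosities tending to $0$.*

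By [10, 14], the condition $q>1$ is sharp in the scales $L^{2,q}(\mathbb T^2)$ and $\dot B^0_{2,q}(\mathbb R^2)$. The new solutions necessarily lie outside $L^2_tH^1$.

**Theorem B.** *Parts 1 and 2 of Theorem A hold for (NS) in every dimension. In particular, uniqueness in $C_tL^2$ fails in three dimensions for the dissipation $(-\Delta)^{5/4}$.*

Both theorems follow from one statement. A *subsolution* is a pair $(v,R)$, where $v\in C_tL^2$ is divergence-free, $R\in C_tL^1$ takes values in the positive semidefinite symmetric matrices, and
$$\partial_tv+Lv+\mathbb P\operatorname{div}(v\otimes v+R)=0 .$$
The *mass* of the stress $R$ is $m_R(t)=\int\operatorname{tr}R(t,x)\,dx$.

**Theorem C.** *Let $(v,R)$ be a subsolution on $[0,T]$. Let $g$ be a continuous function such that, at each time, either $g(t)>2m_R(t)$ or $g(t)=m_R(t)=0$. For every $\varepsilon>0$ there is a solution $u$ such that:*

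* (a) $\|u(t)\|_2^2=\|v(t)\|_2^2+g(t)$ *for all $t$;*
* (b) $u(t)=v(t)$ *whenever $g(t)=0$;*
* (c) $u-v\in C([0,T];B^{d/2}_{1,q})$ *for every $q>1$;*
* (d) $\|u(t)-v(t)\|_1\le\varepsilon$ *and* $\|u(t)-v(t)\|_2^2\le g(t)+\varepsilon$ *for all $t$.*

### The idea

The starting point is the endpoint argument of Chevyrev, Oh and Wang [8, §4] for the cubic heat equation, which has precursors in [1, 20]. At their endpoint regularity, one high-frequency block transfers too little to low frequencies. However, the transfer has a fixed sign and does not depend on the frequency. The transfers from a lacunary family of blocks therefore add up, while a Besov norm sees only the $\ell^q$ norm of the amplitudes.

We use this principle to remove a Reynolds stress. Convex integration [4, 9] usually removes a fixed proportion of the stress at each step, and critical viscosity obstructs this. We show that a stress of mass $m$ can still be reduced to mass $m-cm^2$. The perturbation has size $O(m)$ and can be placed at any sufficiently high frequency, with $c$ independent of the frequency. Repeating this along lacunary frequencies gives $m_n=O(1/n)$. The stress thus disappears, and the perturbations are summable in $\ell^q$ for every $q>1$.

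For the single step, we concentrate the whole stress into at most two thin, fast blobs whose time average is the original stress. We then solve the Stokes equation driven by these blobs exactly. The resulting velocity is nearly parallel to the blobs, so its square absorbs a small part of them.

The use of a moving object that reproduces the stress on average comes from Bruè, Colombo and Kumar [2]. Our velocity is a viscous version of the temporal corrector of [3, 4], used here as the main perturbation. Amplitudes of size $1/n$ also appear in Fujii's forced stationary construction [12].

## 2. Preliminaries

We use the operator norm on matrices. For a symmetric matrix field $D$, set $D^\sharp=D+|D|\,\mathrm{Id}$. Then
$$D^\sharp\ge0,\qquad \operatorname{tr}D^\sharp\le2d|D|,\qquad \mathbb P\operatorname{div}D^\sharp=\mathbb P\operatorname{div}D. \tag{2.1}$$

Let $\Delta_j$, $j\ge0$, be the inhomogeneous Littlewood–Paley projections. We use the following standard multiplier bounds (cf. [5, Chapter 2]), which pass to $\mathbb T^d$ by periodizing the kernels. For $j\ge0$,
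$$\|\Delta_jf\|_1\le C\|f\|_1,\qquad \|\Delta_jf\|_2\le C2^{jd/2}\|\Delta_jf\|_1,\qquad\|\Delta_j\mathbb P\operatorname{div}f\|_1\le C2^j\|f\|_1 . \tag{2.2}$$
For $j\ge1$,
$$\begin{gathered}\|\Delta_j\mathbb Pf\|_1+2^{-j\gamma}\|\Delta_jLf\|_1\le C\|\Delta_jf\|_1,\qquad \|\Delta_jf\|_1\le C2^{-jd}\|\nabla^df\|_1,\\ \|\Delta_je^{-tL}f\|_1\le Ce^{-ct2^{j\gamma}}\|\Delta_jf\|_1 .\end{gathered} \tag{2.3}$$
The kernel $K_t$ of $e^{-tL}$ is a dilate of a fixed $L^1(\mathbb R^d)$ function, periodized if $\Omega=\mathbb T^d$. So $t\mapsto K_t$ is bounded and continuous from $(0,\infty)$ to $L^1$.

For a time-dependent field $w$, write
$$\beta_j(w)=2^{jd/2}\sup_t\|\Delta_jw(t)\|_1 .$$
By the definition of the Besov norm and by (2.2),
$$\sup_t\|w\|_{B^{d/2}_{1,q}}\le\|\beta(w)\|_{\ell^q},\qquad \sup_t\|w\|_2\le C\|\beta(w)\|_{\ell^2}. \tag{2.4}$$

**Lemma 1.** *Let $v\in C([0,T];L^2)$. If $w_k$ is bounded in $C_tL^2$ and tends to $0$ in $C_tL^1$, then $\sup_t\int|v||w_k|\,dx\to0$.*

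*Proof.* The integral is at most $A\|w_k\|_1+\|v1_{|v|>A}\|_2\|w_k\|_2$. Since $v([0,T])$ is compact in $L^2$, we have $\sup_t\|v1_{|v|>A}\|_2\to0$ as $A\to\infty$. ∎

## 3. A travelling Stokes flow

Fix $M>0$ and put $\kappa=1/(100d)$. Let $\mathbf e=(1,0,\dots,0)$ and
$$a(\xi)=\frac{-i\xi_1}{|\xi|^\gamma-i\xi_1}\Big(\mathbf e-\frac{\xi_1\xi}{|\xi|^2}\Big),\qquad a(0)=0 .$$
Note that $|a|\le1$ and $a(-\xi)=\overline{a(\xi)}$.

**Lemma 2.** *There is $\rho\in C_c^\infty(\mathbb R^d)$ with $0\le\rho\le\frac1{2M}$, $\int\rho=1$ and $\|(a-\mathbf e)\hat\rho\|_2<\kappa\|\hat\rho\|_2$.*

*Proof.* Take a probability density $\rho_0\in C_c^\infty$ and set $\rho(x)=\delta^{2d+1}\rho_0(\delta^3x_1,\delta^2x')$, where $x=(x_1,x')$. Then
$$\frac{\|(a-\mathbf e)\hat\rho\|_2^2}{\|\hat\rho\|_2^2}=\frac1{\|\hat\rho_0\|_2^2}\int|a(\delta^3\eta_1,\delta^2\eta')-\mathbf e|^2\,|\hat\rho_0(\eta)|^2\,d\eta .$$
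Fix $\eta$ with $\eta_1\ne0$ and $\eta'\ne0$, and let $\xi=(\delta^3\eta_1,\delta^2\eta')$. Then $|\xi|^\gamma/|\xi_1|=O(\delta^{2\gamma-3})$ and $|\xi_1|/|\xi|=O(\delta)$. Since $\gamma\ge2$, it follows that $a(\xi)\to\mathbf e$ as $\delta\to0$. By dominated convergence, any small $\delta$ works. ∎

Fix this $\rho$ and put $\sigma=\|\rho\|_2$. From now on, constants $C$ may depend on $d$ and $\rho$. For a large integer $k$ set
$$\lambda=2^k,\qquad\mu=\lambda^{d/2},\qquad\text{so that}\quad\lambda^\gamma=\mu\lambda .$$
For each unit vector $e$, fix an orthogonal matrix $O_e$ with $O_e\mathbf e=e$, and set $\rho^e(x)=\lambda^d\rho(\lambda O_e^Tx)$. On $\mathbb T^d$ we periodize $\rho^e$; for large $k$ the translates have disjoint supports. Thus
$$\int\rho^e=1,\qquad 0\le\rho^e\le\frac{\mu^2}{2M},\qquad\|\mu^{-1}\rho^e\|_2=\sigma. \tag{3.1}$$
Define a smooth, real, divergence-free field $W^e$ on $\Omega$ by
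$$\widehat{W^e}(\xi)=\frac{-i\,e\cdot\xi}{|\xi|^\gamma-i\mu\, e\cdot\xi}\;\widehat{\mathbb P(\rho^ee)}(\xi),\qquad\widehat{W^e}(0)=0 .$$
On the torus, $\xi$ ranges over $2\pi\mathbb Z^d$.

**Lemma 3.** *For each $e$ and all large $k$, we have $|\widehat{W^e}|\le\mu^{-1}$ and*
$$-\mu\, e\cdot\nabla W^e+LW^e+\mathbb P\operatorname{div}(\rho^e\,e\otimes e)=0, \tag{3.2}$$
$$\|W^e-\mu^{-1}\rho^ee\|_2\le\kappa\sigma, \tag{3.3}$$
$$\|\Delta_jW^e\|_1\le C\mu^{-1}\min(1,2^{(k-j)d})\qquad(j\ge1). \tag{3.4}$$

*Proof.* Equation (3.2) restates the definition. Since $\lambda^\gamma=\mu\lambda$,
$$\widehat{W^e}(\lambda O_e\eta)=\mu^{-1}O_e\,a(\eta)\hat\rho(\eta).$$
This gives the pointwise bound.

By Plancherel, on $\mathbb R^d$ the square of the left side of (3.3) equals $(2\pi)^{-d}\|(a-\mathbf e)\hat\rho\|_2^2$, which is less than $\kappa^2\sigma^2$. On $\mathbb T^d$ it is a Riemann sum of mesh $2\pi/\lambda$ for the same integral. The integrand is bounded, rapidly decreasing and continuous away from $0$, so the sums converge. This proves (3.3).

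For (3.4), let $P=\mathbb P(\rho^ee)$. The identity
$$\frac{-i\mu\, e\cdot\xi}{|\xi|^\gamma-i\mu\, e\cdot\xi}=1-\int_0^\infty|\xi|^\gamma \exp\big(-s|\xi|^\gamma+is\mu\, e\cdot\xi\big)\,ds$$
gives
$$\mu\Delta_jW^e=\Delta_jP-\int_0^\infty(Le^{-sL}\Delta_jP)(\cdot+\mu se)\,ds .$$
By (2.2) and (2.3), $\mu\|\Delta_jW^e\|_1\le C\|\Delta_j\rho^e\|_1\le C\min(1,\lambda^d2^{-jd})$. ∎

## 4. One step

**Proposition 4.** *There are $c_0,C_0>0$, depending only on $d$ and $M$, with the following property. Let $I\subset\mathbb R$ be open and $0<\Gamma\le M$. Let $R\in C_c(I;L^1)$ satisfy $R\ge0$ and $m_R\le\Gamma$. For every $\varepsilon>0$ there are a divergence-free $w\in C_c(I;B^{d/2}_{1,1})$ and a stress $R'\in C_c(I;L^1)$, $R'\ge0$, such that*
$$\partial_tw+Lw+\mathbb P\operatorname{div}(w\otimes w+R'-R)=0 \tag{4.1}$$
*and, at all times,*
$$m_{R'}\le m_R-\tfrac12\|w\|_2^2+\varepsilon,\qquad \|w\|_2^2\ge c_0m_R^2-\varepsilon, \tag{4.2}$$
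$$\sum_{j\ge0}\beta_j(w)\le C_0\Gamma,\qquad\|w\|_1\le\varepsilon. \tag{4.3}$$

*Proof.* We choose a small $\tau\in(0,\Gamma/d)$, then a length $r>0$, and finally let $k\to\infty$. The notation $o(1)$ refers to this last limit and is uniform in time.

**Step 1: averaging the stress along segments.** There is a finite sum
$$R_*=\sum_{i=1}^N\theta_i(t)f_i(x)\,\omega_i\otimes\omega_i\qquad\text{with}\qquad\sup_t\|R-R_*\|_1\le\tau .$$
Here $0\le\theta_i\in C_c(I)$, the $\omega_i$ are unit vectors, and the $f_i$ are probability densities supported in a compact set $Q$. To obtain it, interpolate $R$ piecewise linearly in time, approximate the finitely many nodal values by positive semidefinite simple functions, and diagonalize their values.

Put $m=\sum_i\theta_i$. Then $|m-m_R|\le d\tau$, so $m\le2\Gamma$.

Let $\chi(s)=(1-|s|)_+$ and define
$$\bar R=\sum_i\theta_i\bar f_i\,\omega_i\otimes\omega_i,\qquad\bar f_i(x)=\int\chi(s)f_i(x-rs\omega_i)\,ds .$$
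Note that $\omega_i\cdot\nabla\bar f_i=r^{-1}\int\chi'(s)f_i(\cdot-rs\omega_i)\,ds$. Fixing $r$ small enough, we therefore have
$$\sup_t\|R-\bar R\|_1\le2\tau,\qquad\sup_t\|\operatorname{div}\bar R\|_1\le4\Gamma/r. \tag{4.4}$$

Fix $\zeta\in C_c^\infty(I;[0,1])$ equal to $1$ near $\operatorname{supp}m$. Suprema in time are now taken over a compact interval $J\supset\operatorname{supp}\zeta$.

**Step 2: moving blobs.** Set
$$h=r/\mu,\qquad t_n=nh,\qquad b_n(t)=m(t_n)\,\chi\Big(\frac{t-t_n}h\Big),\qquad b=\sum_{n\in\mathbb Z}b_n .$$
Only finitely many $b_n$ are nonzero. At each time at most two are nonzero, and their indices are consecutive. Moreover,
$$b=m+o(1),\qquad b\le2\Gamma,\qquad\sum_n|b_n'|\le4\Gamma\mu/r\quad\text{a.e.} \tag{4.5}$$

We claim that one can choose $(i_n,y_n)\in\{1,\dots,N\}\times Q$, depending on $k$, so that
$$h\sum_nm(t_n)\Phi(t_n,i_n,y_n)\longrightarrow\sum_i\iint\theta_i(t)f_i(y)\Phi(t,i,y)\,dy\,dt \tag{4.6}$$
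for every continuous $\Phi$ on $J\times\{1,\dots,N\}\times Q$.

Indeed, when $m(t_n)>0$, choose the pairs independently at random with law $\theta_i(t_n)f_i(y)\,dy/m(t_n)$. Choose the other pairs arbitrarily. The expectation of the left side of (4.6) is a Riemann sum for the right side. Its variance is $O(h)$, which is summable in $k$. By Chebyshev's inequality and the Borel–Cantelli lemma, almost surely (4.6) holds for a countable dense set of $\Phi$. Both sides are $O(\|\Phi\|_\infty)$ uniformly in $k$, so the claim follows.

Choose signs successively so that the vectors $e_n=\pm\omega_{i_n}$ satisfy $e_n\cdot e_{n+1}\ge0$. Put
$$X_n(t)=y_n+\mu(t-t_n)e_n,\qquad\rho_n=\rho^{e_n}(x-X_n(t)),\qquad W_n=W^{e_n}(x-X_n(t)),$$
and define
$$F=\sum_nb_n\rho_n\,e_n\otimes e_n,\qquad U=\mu^{-1}\sum_nb_n\rho_ne_n,\qquad V=\sum_nb_nW_n .$$
Only the finitely many directions $\pm\omega_i$ occur, so Lemma 3 applies to all of them for large $k$.

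We have $m_F=b$. For large $k$, the supports of $F$ and $\bar R$ lie in a fixed compact set $\mathcal S\subset\mathbb R\times\Omega$, and $\zeta=1$ on the support of every $b_n$. Also,
$$\iint\phi\,(F-\bar R)\,dx\,dt\to0\qquad\text{for every continuous }\phi. \tag{4.7}$$
To see this, substitute $t=t_n+hs$ in the $n$th term of $F$, so that $X_n=y_n+rse_n$. Since $\chi$ is even and $\phi$ is uniformly continuous on compact sets, $\iint\phi F$ differs by $o(1)$ from the left side of (4.6) with
$$\Phi(t,i,y)=\int\chi(s)\phi(t,y+rs\omega_i)\,ds\;\omega_i\otimes\omega_i .$$
For this $\Phi$, the right side of (4.6) is $\iint\phi\bar R$.

**Step 3: positivity and size.** For $z\in\mathbb R^d$, Cauchy–Schwarz, (3.1) and $b\le2M$ give
$$(U\cdot z)^2\le\Big(\mu^{-2}\sum_nb_n\rho_n\Big)\sum_nb_n\rho_n(e_n\cdot z)^2\le z\cdot Fz .$$
Hence
$$F-U\otimes U\ge0,\qquad\int\operatorname{tr}(F-U\otimes U)\,dx=b-\|U\|_2^2 . \tag{4.8}$$
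Because $e_n\cdot e_{n+1}\ge0$, the cross term in $\|U\|_2^2$ is nonnegative. Also $\sum b_n^2\ge b^2/2$. With (3.1) and (3.3), this yields
$$\tfrac12\sigma^2b^2\le\|U\|_2^2\le\sigma^2b^2,\qquad\|V-U\|_2\le\kappa\sigma b\le2\kappa\|U\|_2 . \tag{4.9}$$

**Step 4: the exact linear response.** Define
$$Y(t)=\int_{-\infty}^tK_{t-s}*(F-\bar R)(s)\,ds,\qquad\tilde w=-\mathbb P\operatorname{div}Y .$$
Then $Y\in C_tL^1$ and
$$\partial_t\tilde w+L\tilde w+\mathbb P\operatorname{div}(F-\bar R)=0. \tag{4.10}$$
We claim that
$$\sup_{t\in J}\|Y(t)\|_1\to0. \tag{4.11}$$

Let $\vartheta:\mathbb R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,\delta]$ and to $1$ on $[2\delta,\infty)$. Since $\|(F-\bar R)(s)\|_1\le4\Gamma$, inserting $\vartheta(t-s)$ into the integral changes $Y(t)$ by at most $C\Gamma\delta$ in $L^1$. The map
$$(s,y)\longmapsto\big[t\mapsto\vartheta(t-s)K_{t-s}(\cdot-y)\big]$$
is continuous from $\mathcal S$ to the Banach space $C(J;L^1)$. By a partition of unity, it is a uniform limit of finite sums $\sum_l\phi_l(s,y)\Psi_l$, with $\phi_l$ continuous and $\Psi_l\in C(J;L^1)$.

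By (4.7), the integral of each such sum against $F-\bar R$ tends to zero in $C(J;L^1)$. As $F-\bar R$ is bounded in $L^1(\mathcal S)$, we obtain $\limsup_k\sup_J\|Y\|_1\le C\Gamma\delta$. Letting $\delta\to0$ proves (4.11).

**Step 5: the response is close to $V$.** By (4.11) and (2.2),
$$\beta_j(\tilde w)\to0\quad\text{for each fixed }j\ge0 . \tag{4.12}$$
By (3.4),
$$\beta_j(V)\le C\Gamma\,2^{-|j-k|d/2}\qquad(j\ge1). \tag{4.13}$$

Let $Z=\tilde w-V$. Equation (3.2) gives $\partial_tV+LV+\mathbb P\operatorname{div}F=\sum_nb_n'W_n$. Subtracting this from (4.10),
$$\partial_tZ+LZ=\mathbb P\operatorname{div}\bar R-\sum_nb_n'W_n,$$
and $Z=0$ for very negative times.

For $j\ge1$, the $j$th block of the right side has $L^1$ norm at most $C\Gamma/r$. This follows from (4.4), (4.5) and (3.4): the factor $\mu$ in $b_n'$ cancels the factor $\mu^{-1}$ in $W_n$. Duhamel's formula and (2.3) now give
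$$\beta_j(Z)\le C\Gamma r^{-1}2^{j(d/2-\gamma)}=C\Gamma r^{-1}2^{-j}\qquad(j\ge1),$$
uniformly in $k$. For each fixed $j\ge1$, (4.12) and (4.13) show that $\beta_j(Z)\to0$. By dominated convergence,
$$\sum_{j\ge1}\beta_j(Z)\to0 .$$

For the lowest block, $\|\Delta_0\tilde w\|_2=o(1)$ by (4.12), and $\|\Delta_0V\|_2=o(1)$ because $|\hat V|\le2\Gamma/\mu$. Combining these facts with (2.4), (4.13) and $\|\tilde w\|_1\le\sum_j2^{-jd/2}\beta_j(\tilde w)$, we get
$$\|Z\|_2=o(1),\qquad\sum_{j\ge0}\beta_j(\tilde w)\le C\Gamma+o(1),\qquad\|\tilde w\|_1=o(1). \tag{4.14}$$
The constant here comes only from (4.13), so it is independent of $R$, $\tau$ and $r$.

**Step 6: the new stress.** Set $w=\zeta\tilde w=V+\zeta Z$. Each $\Delta_jw$ lies in $C_tL^1$, so (4.14) gives $w\in C_c(I;B^{d/2}_{1,1})$. It also gives (4.3) for large $k$. By (4.10),
$$\partial_tw+Lw+\mathbb P\operatorname{div}(F-\bar R+\zeta'Y)=0 .$$
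Define
$$D=U\otimes U-w\otimes w+R-\bar R+\zeta'Y,\qquad R'=F-U\otimes U+D^\sharp .$$
Then $R'\in C_c(I;L^1)$. By (2.1) and (4.8), $R'\ge0$ and (4.1) holds.

By (4.9),
$$\|U\otimes U-V\otimes V\|_1\le\|U-V\|_2\big(\|U\|_2+\|V\|_2\big)\le5\kappa\|U\|_2^2 .$$
With (4.4), (4.11) and (4.14), this gives $\|D\|_1\le5\kappa\|U\|_2^2+2\tau+o(1)$. Since $10d\kappa=\frac1{10}$,
$$m_{R'}\le b-\|U\|_2^2+2d\|D\|_1\le m_R-\tfrac9{10}\|U\|_2^2+5d\tau+o(1).$$
Finally, $2\kappa\le\frac1{100}$, so (4.9) and (4.14) imply
$$\tfrac14\sigma^2b^2-o(1)\le\|w\|_2^2\le\tfrac{11}{10}\|U\|_2^2+o(1).$$
Recall that $|b-m_R|\le d\tau+o(1)$. Taking $\tau$ small and then $k$ large proves (4.2) with $c_0=\sigma^2/4$. ∎

## 5. Proof of Theorem C

If $g\equiv0$, then $R=0$ and we take $u=v$. Otherwise put
$$G=\{t\in[0,T]:g(t)>0\},\qquad M=\max g,\qquad E=\|v\|_2^2+g .$$
For $u\in C_tL^2$, define the energy gap $g_u=E-\|u\|_2^2$ and its maximum $\Gamma(u)=\max g_u$. Call a subsolution $(u,S)$ *admissible* if
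$$2m_S<g_u\le M\ \text{ on }G,\qquad u=v\text{ and }S=0\ \text{ off }G .$$
The pair $(v,R)$ is admissible.

**Lemma 5.** *There is $c=c(d,M)>0$ with the following property. If $(u,S)$ is admissible and $\Gamma=\Gamma(u)$, there are admissible pairs $(u+w,S')$ with $w\in C_tB^{d/2}_{1,1}$,*
$$\Gamma(u+w)\le\Gamma-c\Gamma^2,\qquad\sum_j\beta_j(w)\le C_0\Gamma,$$
*and $\sup_t\|w\|_1$ arbitrarily small.*

*Proof.* Let $f$ be a probability density on $\Omega$. Adding $d^{-1}(g_u/3-m_S)_+f\,\mathrm{Id}$ to $S$ preserves admissibility. We may therefore assume $m_S\ge g_u/3$.

Let $\psi=\min\{1,(6g_u/\Gamma-2)_+\}$. It equals $1$ where $g_u\ge\Gamma/2$ and vanishes where $g_u\le\Gamma/3$. Extend $\psi S$ to all times by $(1+t)_+(\psi S)(0)$ for $t<0$ and by $(1+T-t)_+(\psi S)(T)$ for $t>T$. The extension has mass at most $\Gamma$ and compact support in the open set
$$I=\mathbb R\setminus\{t\in[0,T]:g_u(t)\le\Gamma/4\}.$$

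Apply Proposition 4 to it with a tolerance $\varepsilon'$, obtaining $w$ and $R'$. On $[0,T]$ set
$$S'=(1-\psi)S+R'+(-u\otimes w-w\otimes u)^\sharp .$$
By (4.1) and (2.1), $(u+w,S')$ is a subsolution. It equals $(u,S)$ outside the compact set $\mathcal K=\{g_u\ge\Gamma/4\}\subset G$.

Let $\varepsilon'\to0$. By (4.3) and Lemma 1, $\sup_t\int|u||w|\to0$. Hence, by (4.2) and uniformly in time,
$$g_{u+w}=g_u-\|w\|_2^2+o(1),\qquad 2m_{S'}\le2m_S-\|w\|_2^2+o(1).$$
The function $g_u-2m_S$ has a positive minimum on $\mathcal K$. So $2m_{S'}<g_{u+w}$ on $G$ when $\varepsilon'$ is small.

Where $g_u\ge\Gamma/2$, we have $m_{\psi S}\ge\Gamma/6$, and (4.2) gives $g_{u+w}\le\Gamma-c_0\Gamma^2/36+o(1)$. Elsewhere $g_{u+w}\le\Gamma/2+o(1)$. The lemma follows with $c=\min\{c_0/72,\,1/(4M)\}$. ∎

Start from $(v_0,R_0)=(v,R)$ and apply Lemma 5 repeatedly. This gives admissible pairs $(v_n,R_n)$ with $v_{n+1}=v_n+w_n$. The positive numbers $\Gamma_n=\Gamma(v_n)$ satisfy $\Gamma_{n+1}^{-1}\ge\Gamma_n^{-1}+c$, so
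$$\Gamma_n\le\frac1{M^{-1}+cn}. \tag{5.1}$$

We make the perturbations lacunary as we choose them. Fix $\delta>0$ and put $j_0=0$. Given $j_n$, take $\sup_t\|w_n\|_1$ so small that
$$\sup_t\|w_n\|_1\le2^{-n-1}\delta,\qquad\sum_{j<j_n}\beta_j(w_n)\le2^{-n}.$$
Then choose $j_{n+1}>j_n$ with $\sum_{j\ge j_{n+1}}\beta_j(w_n)\le2^{-n}$.

The windows $[j_n,j_{n+1})$ are disjoint. Hence, for $1<q<\infty$ and $N\le N'$,
$$\Big\|\beta\Big(\sum_{n=N}^{N'}w_n\Big)\Big\|_{\ell^q}\le C_0\Big(\sum_{n\ge N}\Gamma_n^q\Big)^{1/q}+2^{2-N}.$$
By (5.1), the right side tends to $0$ as $N\to\infty$. By (2.4), $\sum w_n$ converges in $C_tB^{d/2}_{1,q}$ for every $q>1$, and in $C_tL^2$.

Let $u=v+\sum_nw_n$. Then $v_n\otimes v_n\to u\otimes u$ in $C_tL^1$. Also $\|R_n\|_1\le m_{R_n}\le\Gamma_n/2\to0$. Passing to the limit in the subsolution equation shows that $u$ is a solution.

Property (a) follows from $0\le E-\|v_n\|_2^2\le\Gamma_n$. Properties (b) and (c) hold by construction. Finally, $\sup_t\|u-v\|_1\le\delta$, and (a) gives
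$$\|u-v\|_2^2=g-2\langle u-v,v\rangle .$$
By (a), $u-v$ is bounded in $C_tL^2$ independently of $\delta$. Lemma 1 therefore gives (d) for small $\delta$. ∎

## 6. Proofs of Theorems A and B

The arguments for parts 1 and 2 work in every dimension, so they also prove Theorem B.

**Part 1.** Apply Theorem C with $v$ the Leray solution, $R=0$ and $g(t)=\delta t$, where $\delta>0$. By (b), $u(0)=u_0$. By (a), $u(t)\ne v(t)$ for $t>0$. By (d), $\sup_t\|u-v\|_2^2\le\delta T+\varepsilon$. Since $0<\sup_t\|u-v\|_1\le\varepsilon$, letting $\varepsilon\to0$ produces infinitely many distinct solutions.

If $u_0$ is not constant, the energy equality gives $\|v(t)\|_2<\|u_0\|_2$ for $t>0$. The same argument with $g(t)=\|u_0\|_2^2-\|v(t)\|_2^2$ gives infinitely many solutions with constant energy.

**Part 2.** Take $v=0$, $R=0$ and $g=E$.

**Part 3.** Take $v=0$, $R=0$ and $g(t)=t$. Then $u\in C_tB^1_{1,q}$ for all $q>1$. Bernstein's inequality gives $B^1_{1,q}\subset\dot B^{2/p-1}_{p,q}$. Real interpolation gives
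$$B^1_{1,q}=(B^0_{1,1},B^2_{1,1})_{1/2,q}\subset(L^1,L^\infty)_{1/2,q}=L^{2,q}.$$

**Part 4.** The rescaling $u\mapsto\nu u(\nu t,x)$ multiplies both $R$ and $g$ by $\nu^2$. So Theorem C holds for every viscosity $\nu>0$.

Let $v$ be the Euler solution, and let a superscript $\ell$ denote spatial mollification at scale $\ell$. Then $v^\ell$ is a subsolution for viscosity $\nu$, with stress
$$R=\Big((v\otimes v)^\ell-v^\ell\otimes v^\ell+\nu\big(\nabla v^\ell+(\nabla v^\ell)^T\big)\Big)^\sharp .$$
Fix $\delta>0$. Since $v([0,T])$ is compact in $L^2$, we can choose $\ell$ so that $\sup_t\|v-v^\ell\|_2\le\delta$ and $2m_R<\delta$ for all sufficiently small $\nu$. For each such $\nu$, Theorem C with $g\equiv\delta$ and $\varepsilon=\delta$ gives a solution $u^\nu$ with
$$\sup_t\|u^\nu-v\|_2\le\delta+\sqrt{2\delta}.$$
Letting $\delta\to0$ completes the proof. ∎
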